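\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\def\paragraph#1{\par\medskip\noindent\textbf{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathsf X}
\newcommand{\V}{\mathsf V}
\newcommand{\W}{\mathsf W}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dn}{dn}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rhp}{Riemann-Hilbert Problem}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Oscillatory stage of noise-induced modulational instability]
{Small-noise asymptotics for the focusing nonlinear Schr\"odinger equation and the oscillatory stage of modulational instability}
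\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a constant solution of the focusing nonlinear Schr\"odinger (NLS) equation is seeded with weak noise, simulations and optical experiments show that the kurtosis of the field performs slowly damped oscillations about the value $2$. This stage of modulational instability is determined for the solutions that leave the background along a Gaussian superposition of growing modes of size $\eps$, with a generic spectrum. At times $\tau\ln(1/\eps)$ with $\tau>1/2$, the solution is shown to converge in law to a random solution that is independent of the spectrum of the noise, stationary in space, and statistically periodic in time. Its kurtosis is computed in closed form in terms of Jacobi theta functions. As $\tau\to\infty$, the period tends to $\pi/2$ and the amplitude of the oscillations is asymptotic to $\pi^{-1/4}(2\tau)^{-5/4}$. Numerical fits had suggested the exponent $3/2$. The limit is identified as the solution of a Riemann-Hilbert problem whose random data are invariant under the loop group of $SU(2)$.
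\end{abstract}

\maketitle

\section{Introduction}

We consider the focusing nonlinear Schr\"odinger (NLS) equation on a unit background,
\begin{equation}\label{nls}
iq_t+q_{xx}+2(|q|^2-1)q=0,\qquad (x,t)\in\R^2 .
\end{equation}
The solution $q=1$ is modulationally unstable: if $0<\eta<1$ and $\lambda=\sqrt{1-\eta^2}$, the mode with wavenumber $2\lambda$ grows at the rate $4\eta\lambda$. We excite a band of these modes at random. Let $0<\eta_1<\eta_2<1$, let $w$ be a real continuous function, and let $B$ be a standard complex Brownian motion. Section~\ref{s:dress} provides a smooth global solution $q^\eps$ of \eqref{nls}, stationary in $x$, such that
\begin{equation}\label{seed}
q^\eps(x,t)=1+2\eps\int_{\eta_1}^{\eta_2}\Big(1+\frac{i\eta}{\lambda}\Big)e^{4\eta\lambda t}\,w(\eta)\Im\big(e^{2i\lambda x}dB(\eta)\big)+O(\eps^2)
\end{equation}
locally uniformly in $(x,t)$. With $L=\ln(1/\eps)$, the linear stage ends at about $t=L/2$. Our concern is what happens afterwards.

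For \emph{localized} perturbations the nonlinear stage is well understood. Biondini and Mantzavinos \cite{bm} proved that a universal modulated elliptic wave fills the wedge $|x|<4\sqrt2\,t$. Discrete spectrum was included in \cite{blm}, and the edge of the wedge is studied in \cite{zgw}. For periodic perturbations with few unstable modes, Grinevich and Santini \cite{gs} described the resulting recurrences.

In practice, however, the instability is usually triggered by noise that is present everywhere. This situation was explored numerically by Agafontsev and Zakharov \cite{az}. They found that the kurtosis $\E|q|^4/(\E|q|^2)^2$ approaches $2$ through almost sinusoidal oscillations. The period is $\pi/2$ in the units of \eqref{nls}, and they fitted the amplitude by the law $t^{-3/2}$. The oscillations were later observed in optical fibers \cite{kars}. The final state has been modeled by a soliton gas \cite{gel}, and the value $2$ has been derived within the kinetic theory of such gases \cite{congy}. Rigorous results include limit theorems for random multi-soliton solutions \cite{ggmn} and global existence for nondecaying data \cite{kwxz}. We know of no derivation, rigorous or formal, of the profile of the oscillations or of their rate of decay. The purpose of this article is to obtain both.

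Let $K$ and $E$ be the complete elliptic integrals with parameter $m$ (the square of the modulus). For $\tau>1/2$ define $m\in(0,1)$ and $0<\eta_-<\eta_+<1$ by
\begin{equation}\label{mdef}
2\tau\,[E-(1-m)K]=1,\qquad P(k):=m+4k^2+4k^4=4(k^2+\eta_-^2)(k^2+\eta_+^2).
\end{equation}
Then $dm/d\tau=-1/(\tau^2K)$, and $m\sim2/(\pi\tau)$ as $\tau\to\infty$. We observe the solution near the time $\tau L$. The observation time and the spectrum of the noise are generic in the following sense.

\paragraph{Hypothesis (H).} \emph{The quadruple $(\tau,\eta_1,\eta_2,w)$ is independent of $B$. Its law does not depend on $\eps$ and has a density with respect to the product of Lebesgue measure on $\R^3$ and Wiener measure on $C[0,1]$. Almost surely $\tau>1/2$ and $0<\eta_1<\eta_-<\eta_+<\eta_2<1$.}

\medskip
The density may be concentrated as close as desired to a prescribed $\tau$ and a prescribed spectrum, for example a flat one.

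\begin{theorem}[Universal limit state]\label{t1}
For each $\tau>1/2$ there is a random smooth solution $q_\tau$ of \eqref{nls} whose law depends on $\tau$ only and, modulo constant phase factors, is invariant under translations of $x$ and under $t\mapsto t+K$. Under {\rm(H)}, as $\eps\to0$,
\[
q^\eps(x,\tau L+t)\longrightarrow q_\tau(x,t_o+t)
\]
in law, jointly with $\tau$, in $L^4_{\rm loc}(\R^2)$ modulo constant phase factors. Given $\tau$, the shift $t_o$ is uniform on $[0,K]$ and independent of $q_\tau$.
\end{theorem}

\begin{theorem}[Oscillation law]\label{t2}
Let
\begin{gather}
H=\int_0^{\eta_-}\frac{d\eta}{\sqrt{P(i\eta)}},\qquad \ell=\frac\pi H\int_0^\infty\frac{dk}{\sqrt{P(k)}},\qquad
F(a)=\frac{\ell\,\theta_1''(a)-2\pi\,\theta_4'(a)}{32\,\theta_1(a)},\label{Fdef}\\
a(t)=\frac\pi2+\frac\pi H\int_{K/4}^t\sin\Big(\tfrac12\arcsin\big(\sqrt m\,\sn 4t'\big)\Big)dt',\label{adef}
\end{gather}
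where $\theta_1,\theta_4$ are the Jacobi theta functions with nome $e^{-\ell}$. Then $\E|q_\tau|^2=1$, and the kurtosis $\kappa_\tau(t)=\E|q_\tau(x,t)|^4$ is
\begin{equation}\label{law}
\kappa_\tau(t)=m+2\dn^2 4t-\frac{d^2}{dt^2}\Big[\tfrac14\ln\theta_1(a(t))+2F(a(t))\Big].
\end{equation}
Its mean over a period is $m+2E/K$, and uniformly in $t$,
\begin{equation}\label{54}
\kappa_\tau(t)=2-\pi^{-1/4}(2\tau)^{-5/4}\cos\frac{2\pi t}{K}+O(\tau^{-2}),\qquad\tau\to\infty .
\end{equation}
\end{theorem}

\begin{theorem}[Single realizations]\label{t3}
The field $|q_\tau|$ is ergodic under the group generated by the translations of $x$ and by $t\mapsto t+K$. Consequently, under {\rm(H)}, the random function
\[
t\longmapsto\frac1{R^2}\sum_{n=0}^{R-1}\int_0^R|q^\eps(x,\tau L+nK+t)|^4dx
\]
converges in law in $L^1_{\rm loc}(\R)$ to $\kappa_\tau(t_o+t)$ when first $\eps\to0$ and then $R\to\infty$.
\end{theorem}

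Since $K\to\pi/2$, these results confirm the period found in \cite{az}. They also show that, \emph{in the limit of small noise, the decay exponent is $5/4$ and not $3/2$}. Two restrictions should be noted. The seed \eqref{seed} contains growing modes only, with a specific $O(\eps^2)$ correction. Also, the phase $t_o$ of a given realization is not determined. We return to these points in Section~\ref{s:disc}.

The proof draws on several known ideas. The identities satisfied by the noise are loop equations, in the spirit of Johansson \cite{joh}, and their leading order is an equilibrium problem of Lax-Levermore type \cite{ll}. That local fields should reduce, modulo derivatives along the commuting flows, to minors of the Hessian of the logarithm of a tau function is an idea of Babelon, Bernard, Nakayashiki and Smirnov \cite{bbs,ns,nak}. We prove the version that we need. The limit is constructed from Pickrell's invariant measure for loop groups \cite{pick}. The equations for its averages are of Knizhnik-Zamolodchikov-Bernard type \cite{kz,ber}, and the auxiliary Lax pair in Section~\ref{s:law} is a form of Krichever's pair for the elliptic Calogero system \cite{kri}.

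Section~\ref{s:dress} sets up the Riemann-Hilbert problem. Section~\ref{s:noise} derives two families of identities that hold as $\eps\to0$, and Section~\ref{s:loop} studies loop-invariant data. Theorems~\ref{t1}, \ref{t2} and \ref{t3} are proved in Sections~\ref{s:limit}, \ref{s:law} and \ref{s:erg}. The Appendix puts Pickrell's theorem into the form used here.

\section{Dressing of the constant background}\label{s:dress}

Traceless $2\times2$ matrices are regarded as vectors in the Pauli basis $\sigma_1,\sigma_2,\sigma_3$, with $A_1\cdot A_2=\frac12\tr A_1A_2$. Hermitian matrices are real vectors, on which $SU(2)$ acts by rotations. We write $E_{12}=\frac12(\sigma_1+i\sigma_2)$.

\paragraph{Germs and loops.}
Let $S\subset\C^+$ be a compact analytic arc or the closure of an analytic Jordan domain. Let $z(k)$ map $\C^+\setminus S$ conformally onto a cylinder $\{z\in\C/2\pi\mathbb Z:0<\Im z<\beta\}$, with the extended real axis going to $\Im z=0$, and extend this map by reflection. We call $\Im z=\beta$ the inner circle.

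A \emph{germ} is a holomorphic $SL_2(\C)$-valued function on $U\setminus S$, where $U$ is a neighborhood of $S$. We write $g_1\sim g_2$ if $g_1g_2^{-1}$ extends holomorphically across $S$. The law of a random germ always means the law of its class. A \emph{loop} is a real-analytic $SU(2)$-valued function on the inner circle, continued analytically to a germ.

\begin{rhp}\label{rhp}
Given a germ $g$, find an $SL_2(\C)$-valued function $D=\mathcal R[g]$, holomorphic on the Riemann sphere outside $S\cup\bar S$, with $D\sim g$, $D(\bar k)^*D(k)=I$ and $D(\infty)=I$.
\end{rhp}

Taking $Dg^{-1}$ as the unknown inside a contour $\Gamma$ around $S$ gives a Schwarz-symmetric jump problem on $\Gamma\cup\bar\Gamma$. By Zhou's vanishing lemma \cite{zhou} it has a unique solution, which depends smoothly on $g|_\Gamma$.

Suppose that $\ln\|g\|\le\Lambda$, with $\Lambda\ge1$, on two circles $\Im z=\beta_1<\beta_2$ near the inner one. The function $n(b)=\max_{\Im z=b}\ln\|D\|$ is convex and $n(0)=0$. The maximum principle for $Dg^{-1}$ gives $n(\beta_2)\le n(\beta_1)+2\Lambda$. Hence
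\begin{equation}\label{bound}
\ln\|D\|\le\frac{2\Lambda|\Im z|}{\beta_2-\beta_1}\quad(|\Im z|\le\beta_1),\qquad \|\partial_z^lD\|\le C_l\Lambda^l\quad(z\in\R).
\end{equation}
When $\Lambda$ has finite moments of all orders, \eqref{bound} justifies the differentiations under expectations below.

\paragraph{The Lax pair.}
Let $\lambda=(1+k^2)^{1/2}$ with cuts $\pm i[1,\infty)$, so that $\lambda>0$ on $\R$ and on $i(-1,1)$. A fundamental solution for the background is
\[
\Psi_0=e^{i\alpha\sigma_1/2}e^{i\vartheta\sigma_3},\qquad\alpha=\tfrac\pi2-\arctan k,\qquad\vartheta=\lambda(x-2kt).
\]
For a germ $\gamma$ along a segment $S\subset i(0,1)$, set
\begin{equation}\label{dress}
D=\mathcal R[\gamma\Psi_0^{-1}],\quad \Psi=D\Psi_0,\quad G=\Psi\sigma_3\Psi^{-1},\quad J=-i\Psi'\Psi^{-1},\quad\zeta=J\cdot G,
\end{equation}
where the prime denotes $\partial_k$. For real $k$, the vectors $G$ and $J$ are real, $|G|=1$ and $G'=i[J,G]$. The functions
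\[
\lambda G=D(k\sigma_3+\sigma_2)D^{-1},\qquad\tilde\zeta:=\lambda(\zeta-\vartheta')=-i(k\sigma_3+\sigma_2)\cdot D^{-1}D'
\]
are holomorphic in $\C\setminus(S\cup\bar S)$. Define $q$ by
\begin{equation}\label{recon}
\lambda G=k\sigma_3+\Q+O(1/k),\qquad \Q=\begin{pmatrix}0&-iq\\ i\bar q&0\end{pmatrix}.
\end{equation}
Since $\Psi\sim\gamma$ for all $(x,t)$, Liouville's theorem gives
\begin{equation}\label{lax}
\Psi_x=i(\lambda G)_+\Psi,\qquad\Psi_t=-2i(k\lambda G)_+\Psi,
\end{equation}
where $+$ denotes the polynomial part. This is the Lax pair of \eqref{nls}, so $q$ is a smooth global solution.

The solution $q^\eps$ is, by definition, the one generated by
\begin{equation}\label{fdef}
\gamma=I+fE_{12},\qquad f(k)=\eps\int_{\eta_1}^{\eta_2}\frac{w(\eta)\,dB(\eta)}{k-i\eta}.
\end{equation}
Linearizing in $\eps$ yields \eqref{seed}.

\begin{lemma}[Moment identities]\label{l:mom}
Let $\gamma$ be a random germ for which $\Lambda$ has all moments, and suppose that $\gamma e^{ix\lambda\sigma_3}$ has the same law for all real $x$. Then $q$ is stationary in $x$, $\E|q|^2=1$, and for real $k$
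\begin{equation}\label{mom}
\E|\lambda G-k\sigma_3-\Q|^2=\partial_t\E\tilde\zeta,\qquad
\E|q_x|^2=\E|q|^4-1=2\lim_{k\to\infty}k^2\,\partial_t\E\tilde\zeta .
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis makes $D$, and hence $\tilde\zeta$, stationary in $x$. By \eqref{lax}, $\zeta_x=\sigma_3\cdot G$ and $\zeta_t=-(4k\sigma_3+2\Q)\cdot G$. It follows that $\E[\lambda G\cdot\sigma_3]=k$ and that
\[
|\lambda G-k\sigma_3-\Q|^2=|q|^2-1+\tilde\zeta_t+2k\tilde\zeta_x .
\]
The expansion of $\lambda G$ at infinity is computed from $G^2=I$ and the first equation in \eqref{lax}. In $\lambda G\cdot\sigma_3$, the coefficient of $k^{-1}$ is $\frac12(1-|q|^2)$. That of $k^{-3}$ is $\frac38[|q_x|^2-(|q|^2-1)^2]$ plus an $x$-derivative. Both have mean zero. Finally, the coefficient of $k^{-1}$ in $\lambda G$ has squared length $\frac14[|q_x|^2+(|q|^2-1)^2]$.
\end{proof}

The lemma applies to \eqref{fdef}, because the factor $e^{ix\lambda\sigma_3}$ only changes the phase of $dB(\eta)$.

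\section{Small-noise asymptotics: preliminaries}\label{s:noise}

In this section $\gamma$ is given by \eqref{fdef}, $x=0$ and $t=\tau L$. The average over $B$ is denoted by $\E$, the average over all variables by $\langle\,\cdot\,\rangle$, and the corresponding norms by $\|\cdot\|_p$.

Our assertions are stable under $L^1$ approximation of the density in (H). We therefore take it to be a smooth, compactly supported function of $\tau,\eta_1,\eta_2$ and finitely many integrals $\int wg_i\,d\eta$ with smooth $g_i$. Fix a segment $\Sigma\subset i(0,1)$ containing all the bands $i[\eta_1,\eta_2]$. Then \eqref{bound} holds with $\|\Lambda\|_p\le C_pL$ for all $p<\infty$. With $\sqrt P$ cut along $\pm i[\eta_-,\eta_+]$ and positive on $\R$, put
\begin{equation}\label{ydef}
y(k)=-\frac{2\tau\sqrt P}{\lambda},\qquad\Omega(k)=\int_i^k\partial_\tau y\,dk,\qquad h(k,\mu)=\frac{G(k)\cdot G(\mu)}{(k-\mu)^2}.
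\end{equation}

\paragraph{Two families of variations.}
For real $\mu\ne0$ let
\[
b_\mu=\frac{\lambda(k)}{\lambda(\mu)(k-\mu)},\qquad v_\mu=\frac{2k\lambda(k)^2}{\lambda(\mu)^2(k^2-\mu^2)} .
\]
Define vector fields on the data $(f,t)$, where $f$ is taken modulo functions holomorphic near $\Sigma$:
\[
\X_\mu:\ \delta f=2ib_\mu f,\ \ \delta t=0;\qquad\quad \V_\mu:\ \delta f=v_\mu f',\ \ \delta t=4t/\lambda(\mu)^2 .
\]
Up to a $k$-independent rotation, which will never matter,
\begin{equation}\label{var}
\X_\mu\Psi=\frac{iG(\mu)}{k-\mu}\Psi-ib_\mu\Psi\sigma_3,\qquad
\V_\mu\Psi=v_\mu\Psi'-\sum_\pm\frac{iJ(\pm\mu)}{k\mp\mu}\Psi .
\end{equation}
Indeed, for either right-hand side, $\delta D\,D^{-1}=\delta\Psi\,\Psi^{-1}+2ik\lambda G\,\delta t$ has the required singular part on $\Sigma$. It is anti-Hermitian on $\R$ and holomorphic outside $\Sigma\cup\bar\Sigma$, including at $\pm\mu$, $\pm i$ and $\infty$. From \eqref{var},
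\begin{equation}\label{varz}
\X_\mu\zeta(k)=-h(k,\mu)-b_\mu',\qquad
\V_\mu\zeta(k)=(v_\mu\zeta)'+\sum_\pm\frac{J(\pm\mu)\cdot G(k)}{(k\mp\mu)^2}.
\end{equation}

\paragraph{Symmetries of the noise.}
The function $b_\mu-b_{-\mu}$ is real on $\Sigma$, so $\X_\mu-\X_{-\mu}$ rotates the phases of $dB$.

The flow of $v_\mu$ induces diffeomorphisms $\varphi$ of the interval $0\le\eta\le1$. The flow of $\V_\mu$ rescales $\tau$, moves $\eta_1$ and $\eta_2$, replaces $B$ by another standard Brownian motion, and replaces $w$ by $\tilde w=(\varphi')^{-1/2}w\circ\varphi$. Under Wiener measure, $\tilde w$ is a Brownian motion with drift $-\varphi''\tilde w/(2\varphi')$. By Girsanov's theorem the flow therefore has a Jacobian, whose derivative has all moments and does not depend on $\eps$. Consequently, for the observables $\mathcal O$ used below, which have moments of all orders together with their derivatives,
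\begin{equation}\label{ibp}
\langle(\X_\mu-\X_{-\mu})\mathcal O\rangle=0,\qquad|\langle\V_\mu\mathcal O\rangle|\le C\|\mathcal O\|_2 ,
\end{equation}
with $C$ independent of $\eps$ and locally uniform in $\mu$.

\paragraph{A Fredholm determinant.}
Let $e(k)$ be the first column of $\Psi_0$ near $\Sigma$ and the second column near $\bar\Sigma$, and let $\psi=De$. Let $d\nu$ equal $\eps w\,dB$ on $i[\eta_1,\eta_2]$ and its complex conjugate on the mirror image. Riemann-Hilbert Problem~\ref{rhp} is equivalent to
\[
\psi(k)=e(k)+\int\psi(p)\,\mathcal T(p,k)\,d\nu(p),\qquad\mathcal T(p,k)=\frac{\det(e(p),e(k))}{k-p}.
\]
Integrals against $d\nu$ are contour integrals against $f$ and its mirror image, so this is an equation with an analytic kernel. Its determinant $Z=\det(1-\mathcal T\nu)$ is real by symmetry and never vanishes, by unique solvability. Hence $Z>0$.

As usual for kernels of this form \cite{iiks}, the resolvent is $R(p,k)=\det(\psi(p),\psi(k))/(k-p)$, and $\delta\ln Z=-\int R(p,p)\,\delta\nu(dp)$. The complex Hessian of $\ln Z$ with respect to $\nu|_\Sigma$ has the kernel
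\[
-R(p,\bar p_1)^2=\Big(\frac{i\,\psi(p_1)^*\psi(p)}{p-\bar p_1}\Big)^2,
\]
which is positive semidefinite. Thus $\ln Z$ is plurisubharmonic.

Modulo functions holomorphic near $\Sigma$, the relation $\Psi\sim I+fE_{12}$ gives $-R(k,k)f\equiv i\zeta$ and $-R(k,k)f'\equiv J\cdot J$. We subtract the background values of $\zeta$ and $J\cdot J$ and move the contours to infinity. Since $Z$ depends on $t$ through $fe^{2i\vartheta}$, the result is
\begin{equation}\label{varZ}
\X_\mu\ln Z=2(\zeta-\vartheta')(\mu),\quad\ \partial_t\ln Z=4\,[k^{-2}]\tilde\zeta,\quad\
\V_\mu\ln Z=\sum_\pm\Big(\vartheta'^2+\frac1{4\lambda^4}-|J|^2\Big)(\pm\mu).
\end{equation}
Here $[k^{-2}]$ denotes a coefficient at infinity. In the last formula the residue at infinity cancels $\delta t\,\partial_t\ln Z$.

\begin{lemma}[Leading order]\label{l:lln}
There is a function $\mathcal F(\tau)$ with $\mathcal F'=2\tau(1-m)$ such that, for all $p<\infty$ and real $\mu\neq0$,
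\[
\|L^{-2}\ln Z-\mathcal F(\tau)\|_p\to0,\qquad\|L^{-1}J(\mu)-y(\mu)G(\mu)\|_p\to0 .
\]
\end{lemma}

\begin{proof}
Fix $(\tau,\eta_1,\eta_2,w)$ with $w\ne0$ almost everywhere, and write $\eta=\sin\phi$. Assign the angle $\omega=\phi$ to $i\eta$ and $\omega=\phi+\pi$ to $-i\eta$. Then
\[
\mathcal T=\frac{-i\,e^{t(\sin2\phi+\sin2\phi')}}{2\sqrt{\cos\phi\cos\phi'}\,\cos\frac12(\omega+\omega')} .
\]
Wick's rule and Cauchy's determinant formula give
\[
\E Z=\sum_{n\ge0}\frac1{n!}\int\prod_{i<j}\Big(\frac{\sin(\phi_i-\phi_j)}{\sin(\phi_i+\phi_j)}\Big)^4\prod_{j=1}^n\frac{\eps^2e^{4t\sin2\phi_j}\,w^2\,d\phi_j}{4\cos^3\phi_j\sin^2\phi_j}.
\]
The double product is at most $e^{-cn(n-1)}$, so only $n\le CL$ matters. The standard Laplace asymptotics for log-gases \cite{bg} (truncation of the kernel for the upper bound, Jensen's inequality for the lower bound) yield
\begin{equation}\label{eq}
L^{-2}\ln\E Z\to\mathcal F(\tau)=\max_{\rho\ge0}\Big\{\int(4\tau\sin2\phi-2)\,d\rho-2\iint\mathcal G\,d\rho\,d\rho\Big\}.
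\end{equation}
Here $\mathcal G=\ln|\sin(\phi+\phi')/\sin(\phi-\phi')|$ is the Green function of the strip $0<\Re\phi<\pi/2$.

To find the maximizer, consider $U=4\tau\Re\int_0^\phi(m-\sin^22\phi)^{1/2}d\phi$. It vanishes on the boundary of the strip and differs from $2\tau\Re\sin2\phi$ by a bounded function. It is harmonic off the interval $\eta_-\le\sin\phi\le\eta_+$. By \eqref{mdef}, $U=1$ on that interval, and $U<1$ on the rest of $(0,\pi/2)$. Hence $U=2\tau\Re\sin2\phi-2\int\mathcal G\,d\rho$ with
\begin{equation}\label{rho}
d\rho=\frac{2\tau}\pi\,(\sin^22\phi-m)_+^{1/2}\,d\phi .
\end{equation}
This measure satisfies the Euler-Lagrange conditions, so it is the unique maximizer. In particular $\mathcal F'=4\int\sin2\phi\,d\rho=2\tau(1-m)$.

We next show that $L^{-2}\ln Z\to\mathcal F$ in probability. The kernel is analytic, so the $n$th term of the Fredholm series has mean modulus at most $e^{CLn-cn^2}$. Up to a negligible error, $Z$ is therefore a polynomial $Z_N$ of degree $N=\lfloor L^{3/2}\rfloor$ in Gaussian variables. The upper bound is Markov's inequality. The lower bound follows from the Carbery-Wright inequality \cite{cw},
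\[
\mathbb P(|Z_N|\le\delta\,\E|Z_N|)\le CN\delta^{1/N},
\]
with $\delta=e^{-L^{7/4}}$.

Up to a phase, the flow of $\X_\mu+\X_{-\mu}$ for a time $c$ multiplies $w$ by $e^{cb}$, where $b=4\eta\lambda/[\lambda(\mu)(\eta^2+\mu^2)]>0$. Flowing backwards for a time $C\Lambda$ brings $Z$ close to $1$. By \eqref{varZ} and \eqref{bound} this shows $|\ln Z|\le C\Lambda^2$, and the first assertion follows.

Now replace $w$ by $e^{cLb}w$. The function $L^{-2}\E\ln Z$ is subharmonic in $c$ and independent of $\Im c$, so it is convex for real $c$. By Jensen's inequality its upper limit is at most the maximum \eqref{eq} with the extra term $2c\int b\,d\rho$, and equality holds at $c=0$. Its derivative at $c=0$ therefore tends to $2\int b\,d\rho$. Phase invariance and \eqref{varZ} show that $\E\zeta$ is even. Evaluating the integral, we obtain $L^{-1}\E\zeta(\pm\mu)\to y(\mu)$.

Finally, apply \eqref{ibp} to $\mathcal O=\ln Z-L^2\mathcal F(\tau)$. By \eqref{varZ},
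\[
L^{-2}\sum_\pm\langle|J(\pm\mu)|^2\rangle\to\Big\langle\frac{8\tau^2(1+2\mu^2)^2-4\tau\mathcal F'}{\lambda(\mu)^2}\Big\rangle=2\langle y(\mu)^2\rangle .
\]
Together with the limit of $\E\zeta$, this gives $\|L^{-1}J-yG\|_2\to0$. The other values of $p$ follow from \eqref{bound}.
\end{proof}

\paragraph{The limiting identities.}
Let $\mathcal I_n$ be the space of rotation-invariant multilinear forms in $n$ vectors $G_1,\dots,G_n$, and let $k_1,\dots,k_n$ be distinct real numbers. Let $\mathcal N_n\subset\mathcal I_n$ be spanned by the following forms: choose $l$, take an invariant multilinear form in the $G_j$ with $j\ne l$, and differentiate it along $\delta G_j=i[G_l,G_j]/(k_j-k_l)$.

Given a deterministic kernel $\bar h$, we consider two conditions on the moments of a random field, with $G_j=G(k_j)$:
\begin{align}
&\E\,\mathcal P(G_1,\dots,G_n)=0&&\text{for all }n\text{ and all }\mathcal P\in\mathcal N_n,\label{I}\\
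&\E\det\big[(h-\bar h)(k_i,k_{d+j})\big]_{i,j=1}^d=0&&\text{for all }d\ge1.\label{II}
\end{align}
Condition \eqref{II} will always come from the following identity for vector fields $V_j$ and functions $\phi_i$:
\begin{equation}\label{null}
\det[V_j\phi_i]=\sum_jV_j(\phi_1C_j)-\phi_1\sum_jV_jC_j .
\end{equation}
Here the $C_j$ are the cofactors of $V_j\phi_1$. By antisymmetry, $\sum_jV_jC_j$ is a sum of products each containing a factor $[V_j,V_l]\phi_i$. The kernel relevant to the noise is
\begin{equation}\label{hbar}
\bar h(k,\mu)=-\chi_\mu'(k)-c_\mu\Omega'(k),\quad
\chi_\mu=\frac{\lambda(k)}{\lambda(\mu)}\,\frac{\mu+k\sqrt{P(k)}/\sqrt{P(\mu)}}{k^2-\mu^2},\quad c_\mu=\frac1{\lambda(\mu)\sqrt{P(\mu)}}.
\end{equation}

\begin{lemma}\label{l:id}
Regard $\E[G(k_1)\otimes\dots\otimes G(k_n)]$ as a bounded function of $\tau,\eta_1,\eta_2,w$ and $k_1,\dots,k_n$. Every weak-$*$ limit point of these moments as $\eps\to0$ satisfies \eqref{I} and \eqref{II} almost everywhere, with $\bar h$ given by \eqref{hbar}.
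\end{lemma}

\begin{proof}
Let $\W_\mu=\frac12(\X_\mu-\X_{-\mu})-\V_\mu/(2Ly(\mu))$ and $\phi=\zeta-Ly$. We integrate in every spectral variable against a smooth test function. The supports are compact and, together with their reflections about $0$, pairwise disjoint. Products of such test functions are total in $L^1$.

We have $\W_\mu t=c_\mu$. By \eqref{var}, \eqref{varz} and Lemma~\ref{l:lln}, after this integration
\[
\W_\mu G(k)=\frac{i[G(\mu),G(k)]}{k-\mu}+o(1),\qquad\W_\mu\phi(k)=-(h-\bar h)(k,\mu)+o(1),\qquad\phi=o(L)
\]
in every norm $\|\cdot\|_p$. Moreover, \eqref{ibp} gives $|\langle\W_\mu\mathcal O\rangle|\le CL^{-1}\|\mathcal O\|_2$. Since the density is arbitrary, \eqref{I} follows.

For \eqref{II} we use \eqref{null}. The function $v_\mu v_{\mu_1}'-v_{\mu_1}v_\mu'$ is a combination of $v_\mu$, $v_{\mu_1}$, $\partial_\mu v_\mu$ and $\partial_{\mu_1}v_{\mu_1}$. Likewise $v_\mu(b_{\mu_1}-b_{-\mu_1})'$ is a combination of $b_\mu-b_{-\mu}$, of $b_{\mu_1}-b_{-\mu_1}$ and of its $\mu_1$-derivative. These derivatives can be moved onto the test functions. Hence the commutator of two integrated fields $\W$ is $L^{-1}$ times a combination of integrated fields $\X_\mu-\X_{-\mu}$ and $L^{-1}\V_\mu$. Both terms on the right of \eqref{null} thus have average $O(L^{-1}\|\phi_1\|_4)=o(1)$.
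\end{proof}

\section{Loop-invariant data}\label{s:loop}

A random germ $\gamma$ is \emph{invariant} if $\gamma u$ has the same law as $\gamma$ for every loop $u$. The Appendix shows that invariant germs exist when $S$ is an analytic Jordan domain. For an invariant germ and $s\in\R$, put
\[
Y=\mathcal R[\gamma e^{s\beta\sigma_3}]\,e^{isz\sigma_3},\qquad\A=-iY^{-1}\partial_zY,\qquad
\mathcal K(z,z_1)=\frac{k'(z)k'(z_1)}{(k(z)-k(z_1))^2}\Ad\big(Y(z)^{-1}Y(z_1)\big).
\]
Thus $Y$ is unitary for real $z$, and $Y\sim\gamma e^{is(z-i\beta)\sigma_3}$. In this section $\ell=\pi^2/\beta$ and $a=2\pi s$. With $\xi=i\pi z/(2\beta)$, define
\[
r(z)=\frac{i\pi}{2\beta}\frac{\theta_1'(\xi)}{\theta_1(\xi)},\qquad
r_s(z)=\frac{i\pi}{2\beta}\frac{\theta_1'(0)\theta_1(\xi+a)}{\theta_1(\xi)\theta_1(a)}\quad(0<s<\tfrac12).
\]
Both functions have the period $2i\beta$, while $r(z+2\pi)=r(z)+\pi/\beta$ and $r_s(z+2\pi)=e^{-2ia}r_s(z)$. Near $z=0$,
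\begin{equation}\label{rexp}
r_s=\frac1z+i\rho_0+\rho_1z+\dots,\qquad\rho_0=\frac\ell{2\pi}\frac{\theta_1'(a)}{\theta_1(a)},\qquad\rho_1=-\frac{\ell^2}{8\pi^2}\frac{\theta_1''(a)}{\theta_1(a)}+c(\ell).
\end{equation}

Let $\epsilon(z)$ be a traceless meromorphic matrix that is Hermitian on both boundary circles, with a simple pole of residue $\sigma$ at a real point $z_1$. Consider the variation
\begin{equation}\label{ward}
\delta Y=\frac{ik'(z_1)\,(Y\sigma Y^{-1})(z_1)}{k(z)-k(z_1)}\,Y-iY\epsilon,\qquad
\delta\A=-\mathcal K(z,z_1)\sigma-\partial_z\epsilon+i[\epsilon,\A].
\end{equation}
Contributions of several poles are added. The argument given for \eqref{var} identifies this variation in two cases.
\begin{enumerate}
\item[(i)] If $\epsilon(z+2\pi)=e^{-ia\sigma_3}\epsilon(z)e^{ia\sigma_3}$, it is induced by a one-parameter group of loops acting on $\gamma$.
\item[(ii)] If $\epsilon=r(z-z_1)\sigma_3$, it is induced by a group of diagonal loops together with $\delta s=-1/(2\beta)$.
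\end{enumerate}

\begin{lemma}\label{l:ex}
For every invariant germ, $\E\|\mathcal R[\gamma](z)\|^4$ is locally bounded in $|\Im z|<\beta$. Invariant germs also exist along segments.
\end{lemma}

\begin{proof}
Take $s=0$ and $\epsilon=[r(z-z_1)-r(z-z_2)]\sigma_3$. For real $z$, the derivative of $\A\cdot\sigma_3$ along this measure-preserving flow is bounded, so it has mean zero. By invariance under constant loops, $\E\mathcal K$ is a scalar. Hence $\E\mathcal K(z,z_1)+r'(z-z_1)$ does not depend on $z_1$. Being symmetric, it is a constant, and this constant is bounded because $Y$ is unitary for real $z$.

It follows that the covariance $\E\Ad(Y(z)^{-1}Y(z_1))$ extends holomorphically to $|\Im z|,|\Im z_1|<\beta$. By Cauchy's estimates, the Taylor series of $\Ad Y$ at a real point converges in mean square within the radius $\beta$. This proves the bound.

Given a segment $S$, apply this to the Jordan domains $S\cup\{\Im z\ge\beta-\delta\}$. The bound is uniform as $\delta\to0$, so a subsequence of the random holomorphic functions $\mathcal R[\gamma_\delta]$ converges in law. If $u$ is a loop for $S$, then $u(z+i\delta)$ is a loop for the larger domain. By continuity of $\mathcal R$, the limit is invariant.
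\end{proof}

In particular, for the representative $\mathcal R[\gamma]$ the variable $\Lambda$ in \eqref{bound} has an exponential moment.

\begin{lemma}[The mean of $\A$]\label{l:j}
For every invariant germ, $0<s<\frac12$ and real $z$, we have $\E\A=j\sigma_3$, where $j=\frac{2\ell}\pi F'(a)$ and $F$ is the function in \eqref{Fdef}.
\end{lemma}

\begin{proof}
\emph{Step 1: the second moment.} Constant diagonal loops show that $\E\A=j(z,s)\sigma_3$, and general constant loops show that $j(z,0)=0$. Case (ii) of \eqref{ward} gives
\[
\E\mathcal K\sigma_3=\big[-r'(z-z_1)+\partial_sj/(2\beta)\big]\sigma_3 .
\]
By symmetry in $z$ and $z_1$, $j$ does not depend on $z$. Case (i), extended by complex linearity to $\epsilon=r_s(z-z_1)E_{12}$, gives $\E\mathcal KE_{12}=-(r_s'+2ijr_s)E_{12}$. The third eigenvalue of $\E\mathcal K$ is the complex conjugate of this one. On the other hand,
\[
\tr\Ad(Y(z)^{-1}Y(z_1))=3-4|\A|^2(z-z_1)^2+\dots .
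\]
Comparing constant terms in $\tr\E\mathcal K$ as $z_1\to z$, we find
\begin{equation}\label{A2}
4\,\E|\A|^2=-\frac{\partial_sj}{2\beta}-4j\rho_0+2\rho_1+(\text{terms independent of }s).
\end{equation}

\emph{Step 2: variation of the modulus.} Keep $\gamma$ and a neighborhood of $S$ fixed, and use the coordinate $\tilde z=z-i\beta$. We now let $\beta$ vary by lengthening the cylinder $-\beta<\Im\tilde z<0$. Together with $S$ it forms a disk, which we identify conformally with $\C^+$. Step 1 applies for every $\beta$.

On the outer circle let $\mathcal B=Y\A Y^{-1}$ and $\mathcal C=Y\sigma_3Y^{-1}$. At fixed $\tilde z$,
\[
\partial_\beta Y=\Theta_1Y,\qquad\partial_sY=\Theta_2Y+i\tilde zY\sigma_3,
\]
where $\Theta_1,\Theta_2$ are holomorphic in the disk. Unitarity of $Y$ on the outer circle forces their Hermitian parts there to be $-\mathcal B$ and $-\beta\mathcal C$. Let $\oint$ be the mean over that circle, and let $\mathcal D(\mathcal B,\mathcal C)=\oint\mathcal B\cdot\partial_n\mathcal C$ be the symmetric Dirichlet form of the harmonic extensions. The Cauchy-Riemann equations give
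\[
\partial_\beta\oint\A\cdot\sigma_3=-\mathcal D(\mathcal C,\mathcal B),\qquad
\partial_s\oint|\A|^2=2\oint\A\cdot\sigma_3-2\beta\,\mathcal D(\mathcal B,\mathcal C).
\]
Hence $\partial_s\oint\E|\A|^2=2\partial_\beta(\beta j)$. Write $j=\frac{2\ell}\pi\partial_a\hat F(\ell,a)$. After adding a function of $\ell$ to $\hat F$, equations \eqref{rexp} and \eqref{A2} become
\begin{equation}\label{heat}
(4\partial_\ell-\partial_a^2)(\theta_1\hat F)=\tfrac18\theta_1'',\qquad0<a<\pi .
\end{equation}
The theta functions are annihilated by $4\partial_\ell-\partial_a^2$, so $F$ also solves \eqref{heat}.

\emph{Step 3: the limit $\beta\to\infty$.} The half-infinite cylinder, $S$, and a point at infinity form a sphere. We claim that $\gamma$ almost surely has a canonical Birkhoff factorization on it. This means that $\gamma\sim\gamma_-$, where $\gamma_-$ is holomorphic off $S$ and equals $I$ at infinity.

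Fix a countable basis of the $\mathfrak{su}(2)$-valued trigonometric polynomials, and consider products $u=\prod_i\exp(c_i\epsilon_i)$ with the $\epsilon_i$ in this basis. With complex $c_i$, such products approximate $\gamma^{-1}$ on a circle close to $S$. So for a sufficiently long product, $\gamma u$ has a canonical factorization for some complex $c$. Failure is the vanishing of a holomorphic Toeplitz determinant, so the factorization then exists for almost every real $c$. Invariance and Fubini's theorem prove the claim.

Near the outer circle, $e^{-s\beta\sigma_3}\gamma_-e^{is\tilde z\sigma_3}=[I+O(e^{-(1-2s)\beta})]e^{isz\sigma_3}$. Thus $Y$ is obtained from this matrix by solving a small-norm problem, and $\A\to s\sigma_3$. By \eqref{bound}, $|\A|\le C\Lambda$ uniformly in large $\beta$. Hence $j$ is bounded, and $j\to s$ locally uniformly on $(0,\frac12)$ as $\ell\to0$. By Poisson summation the same holds for $\frac{2\ell}\pi F'$. Indeed, inside $(0,\pi)$ both $\theta_1$ and $\theta_4$ are asymptotic to $(\pi/\ell)^{1/2}e^{-(a-\pi/2)^2/\ell}$.

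\emph{Step 4: uniqueness.} Let $\Delta=\hat F-F$. The function $\theta_1\Delta$ solves the heat equation and vanishes at $0$ and $\pi$. For each integer $n\geq 2$, the integral
\[
\int_0^\pi\theta_1\Delta\,\big(e^{n^2\ell/4}\sin na-\sin\tfrac{n\pi}2\,e^{\ell/4}\sin a\big)\,da
\]
is therefore independent of $\ell$. It does not change if $\Delta(\ell,\pi/2)$ is subtracted from $\Delta$. Near $\pi/2$, the remaining part of $\Delta$ is $o(|a-\frac\pi2|/\ell)$ by Step 3, and the bracket is $O(|a-\frac\pi2|+\ell)$. So the integral tends to $0$ as $\ell\to0$. It follows that $\theta_1\Delta$ is a multiple of $\theta_1$, that is, $\partial_a\Delta=0$.
\end{proof}

\section{The limit state: proof of Theorem \ref{t1}}\label{s:limit}

\paragraph{The identities determine the law.}

\begin{lemma}\label{l:rig}
For almost every $(k_1,\dots,k_n)$, the space $\mathcal I_n$ is spanned by $\mathcal N_n$ and, if $n=2d$, by the minors $\det[h(k_u,k_v)]_{u\in\mathcal U,\,v\notin\mathcal U}$ with $|\mathcal U|=d$. Hence \eqref{I} and \eqref{II} determine all rotation-invariant moments of $G$ in terms of $\bar h$.
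\end{lemma}

\begin{proof}
Coupling $G_1,G_2,\dots$ successively gives a basis of $\mathcal I_n$. It is indexed by the sequences of spins $0=l_0,l_1,\dots,l_n=0$ with steps $0,\pm1$ and no flat step at height $0$.

Take $k_j=T^j$ with $T\to\infty$. After rescaling, the derivative defining $\mathcal N_n$ tends to the simultaneous rotation of $G_1,\dots,G_{l-1}$ about $G_l$. Applied to a basis element, this inserts a flat step at the position $l$. By semicontinuity of the rank, for generic $k_j$ the codimension of $\mathcal N_n$ is at most the number of paths without flat steps. These are the Dyck paths, and there are none for odd $n$.

Let $n=2d$, and attach to each Dyck path the minor in which $\mathcal U$ is the set of its up-steps. It suffices to show that these minors are independent modulo $\mathcal N_n$.

Take an invariant germ on a Jordan domain, let $s$ be uniform on $[0,1]$, and put $G=Y\sigma_3Y^{-1}$. Identify $(s+1,\gamma)$ with $(s,\gamma e^{i(z-i\beta)\sigma_3})$. The flows (ii) of \eqref{ward} then commute and preserve the probability measure. This gives \eqref{I}. Formula \eqref{null} with $\phi=\A\cdot\sigma_3$ gives \eqref{II}, with $\bar h(k_u,k_v)=-z'(k_u)z'(k_v)\,r'(z_u-z_v)$ and $z_u=z(k_u)$. Expanding \eqref{II}, we see that the mean of each minor of $h$ is the same minor of $\bar h$.

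Thus, if a combination of minors lies in $\mathcal N_n$, the same combination of the $\det[r'(z_u-z_v)]$ vanishes. We may perturb the real-analytic parametrization $k(z)$ with $\beta$ fixed, so this happens for an open set of $(z_1,\dots,z_n)$. The products of $r'(z_u-z_v)$ over different perfect matchings are linearly independent, as their double poles show. The noncrossing matching of the Dyck path $\mathcal U$ occurs in the minor for $\mathcal U'$ only if $\mathcal U'$ contains one end of each arc. In that case either $\mathcal U'=\mathcal U$, or the elements of $\mathcal U'$ have a larger sum. By this triangularity the combination is trivial.
\end{proof}

\paragraph{Construction of $q_\tau$.}
From now on $S=i[\eta_-,\eta_+]$. We define $q_\tau$ as the solution \eqref{dress}, \eqref{recon} generated by an invariant germ along $S$. Lemma~\ref{l:uniq} will show that the law of this germ is unique. Since $e^{ix\lambda\sigma_3}$ is a loop, Lemma~\ref{l:mom} applies.

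The function $\Omega$ in \eqref{ydef} changes sign across the cuts of $\lambda$ and equals $-2k\lambda+O(1)$ at infinity. In the notation of Lemma~\ref{l:lln}, $\Im\Omega=-\frac12\partial_\tau U$, so $\Omega$ is real on $\R$ and on both sides of $S$. The mass of \eqref{rho} is $\frac{2\tau}\pi(E'-mK')$, where $E',K'$ are the complementary integrals. By Legendre's relation its $\tau$-derivative is $1/K$. Hence the period of $\Omega$ around $S$ is $\pm2\pi/K$, and $e^{-iK\Omega\sigma_3}$ is a diagonal loop of winding number $\pm1$. By uniqueness in Riemann-Hilbert Problem~\ref{rhp},
\begin{equation}\label{per}
\Psi(x,t+K;\gamma)\,e^{-iK\Omega\sigma_3}=\Psi(x,t;\gamma e^{-iK\Omega\sigma_3})
\end{equation}
up to a constant diagonal rotation. This proves the periodicity stated in Theorem~\ref{t1}.

Let $x=0$, let $t$ be uniform on $[0,K]$, and identify $(t+K,\gamma)$ with $(t,\gamma e^{-iK\Omega\sigma_3})$. The function $\chi_\mu$ in \eqref{hbar} is real on $S$. Therefore the flows
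\begin{equation}\label{flows}
\delta t=c_\mu,\qquad\delta\gamma=-i\chi_\mu\gamma\sigma_3
\end{equation}
commute and preserve the measure. Since $\chi_\mu=2c_\mu k\lambda+O(1)$ at infinity, they act by the first formula in \eqref{var} with $\chi_\mu$ in place of $b_\mu$. The function $\phi=\zeta-t\Omega'$ respects the identification, and $\delta\phi=-(h-\bar h)$. By \eqref{null}, the field $G$ of $q_\tau$ at a uniform time satisfies \eqref{I} and \eqref{II} \emph{with the same kernel \eqref{hbar} as the noise}.

\paragraph{The limit $\eps\to0$.}
The unit ball of $L^\infty(\R;\R^3)$ is weak-$*$ compact, and the invariant moments determine a law on its quotient by rotations. By Lemmas~\ref{l:id} and \ref{l:rig}, the field $G$ of $q^\eps$ at $(0,\tau L)$ converges in law in this quotient, jointly with $\tau$, to the field $G$ of $q_\tau$ at a uniform time. The same holds at $(x,\tau L+t)$ for fixed $x,t$, by stationarity and because a shift of $\tau$ by $t/L$ changes the density by $o(1)$.

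It remains to pass from $G$ to $q$. We use Lemmas~\ref{l:mom} and \ref{l:lln} and \eqref{varZ}, and integrate by parts in $\tau$:
\begin{gather}
\langle|q^\eps_x|^2\rangle=\langle|q^\eps|^4\rangle-1=\tfrac12\langle\partial_t^2\E\ln Z\rangle\to\tfrac12\langle\mathcal F''\rangle=\langle m+2E/K\rangle-1,\label{m4}\\
\langle|\lambda G-k\sigma_3-\Q|^2\rangle\to\langle\lambda\Omega'+2+4k^2\rangle=O(k^{-2}).\label{Gq}
\end{gather}
By \eqref{m4}, equation \eqref{nls} and the Aubin-Lions lemma, the shifted solutions are tight in $L^2_{\rm loc}(\R^2)$. By \eqref{lax}, $G_x$ and $G_t$ are bounded in mean, locally in $k$. So the maps $(x,t)\mapsto G(x,t,\cdot)$ are tight for local convergence in measure.

Consider a joint limit point $(q,G)$. At almost every $(x,t)$, the field $G$ has, up to rotation, the law found above. In particular $|G|=1$, so the convergence of $G$ is strong in $L^2_{\rm loc}$, and the Lax equations for $G$ pass to the limit. Also, $\lambda G$ is holomorphic for large $k$, with a simple pole at infinity. By \eqref{bound} and Lemma~\ref{l:ex}, its supremum over a sufficiently large circle is square integrable. Fatou's lemma and \eqref{Gq} show that \eqref{recon} holds in the limit.

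The Lax equations therefore read
\[
G_x=i[(\lambda G)_+,G],\qquad G_t=-2i[(k\lambda G)_+,G].
\]
These are autonomous ordinary differential equations for $\lambda G$ in the Banach space of continuous functions on that circle. Hence $G$ at a single point determines $q$ everywhere. A rotation that preserves the leading term in \eqref{recon} multiplies $q$ by a constant phase. Thus $q$ has the law of $q_\tau(x,t_o+t)$ modulo phases.

Finally, $\E\zeta-t\Omega'$ is $K$-periodic by \eqref{per}. So Lemma~\ref{l:mom} gives $\E|q_\tau(x,t_o)|^4=1+\frac12\mathcal F''$, which agrees with the limit in \eqref{m4}. Convergence of the fourth moments upgrades $L^2_{\rm loc}$ to $L^4_{\rm loc}$. This establishes Theorem~\ref{t1}.

\section{The oscillation law: proof of Theorem \ref{t2}}\label{s:law}

We factor $\Psi=Y\Upsilon$, where $Y$ is as in Section~\ref{s:loop} and $\Upsilon$ is deterministic and carries the singularities of $\Psi_0$. Take $x=0$. For our segment $S$,
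\[
z=C\int_0^k\frac{dk}{\sqrt P},\qquad C=\frac\beta H,\qquad z(+\infty)=\pi,
\]
so $\pi^2/\beta$ is the number $\ell$ in \eqref{Fdef}. The functions $k^2$ and $k\sqrt P$ are elliptic in $z$, with periods $2\pi$ and $2i\beta$.

\paragraph{An auxiliary Lax pair.}
For $0<a<\pi$ let $\Phi=-\frac C2r_s(z-\pi)$ and $\Phi^*(z)=\overline{\Phi(\bar z)}$. Then $\Phi=k+O(1)$ at $z=\pi$, and $\Phi$ vanishes at $z=\pi+2i\beta a/\pi$. Denote the values of $k^2$ and $k\sqrt P$ at this zero by $-\varrho^2$ and $iA$. Thus
\[
A^2=\varrho^2P(i\varrho),\qquad d\varrho^2/da=4HA/\pi .
\]
Comparing poles of elliptic functions, we obtain
\begin{equation}\label{Phi}
\Phi\Phi^*=k^2+\varrho^2,\qquad\Phi=(k^2+\varrho^2)^{1/2}e^{i\varphi},\qquad\sqrt P\,\varphi'=\frac A{k^2+\varrho^2}+C\rho_0 .
\end{equation}

Let $(a,p)$ solve
\begin{equation}\label{ode}
\dot a=-\pi p/H,\qquad\dot p=2A,
\end{equation}
with $p=0$, $\varrho=1$ and $a<\pi/2$ at $t=0$. Then $p^2+\varrho^2=1$ for all $t$, and $\dot p^2=4(1-p^2)[m-4p^2(1-p^2)]$. Hence
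\[
p=-\sin\big(\tfrac12\arcsin(\sqrt m\sn4t)\big),\qquad 2\varrho^2-1=\dn4t,
\]
and $a$ is the function \eqref{adef}. Define
\[
N=\begin{pmatrix}p&\Phi\\ \Phi^*&-p\end{pmatrix},\qquad
M=-\frac{ik\sqrt P}{k^2+\varrho^2}\,N+\frac i2\dot\varphi\,\sigma_3+\frac A{k^2+\varrho^2}\begin{pmatrix}0&\Phi\\-\Phi^*&0\end{pmatrix}.
\]
Then $N^2=\lambda^2I$, and \eqref{Phi} and \eqref{ode} give $\dot N=[M,N]$.

The matrix $M$ is anti-Hermitian on both boundary circles, and $M+2ikN$ is regular at $k=\infty$. There are no other poles. For the off-diagonal entries this follows from the definition of $A$. For the diagonal entries it follows from $\dot N=[M,N]$, because $\Phi$ and $\Phi^*$ have no common zero when $a\ne\pi/2$; the case $a=\pi/2$ follows by continuity.

\paragraph{The deterministic factor.}
At $t=0$, the function $\Phi/(k-i)$ has no zeros or poles in $|\Im z|\le\beta$. Its argument changes by $-2a$ over a real period. Indeed, on the inner circle $k-i$ does not wind, and the change in $\arg r_s$ is found by continuity from $a\to0$. Let $\Upsilon$ solve $\dot\Upsilon=M\Upsilon$ with
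\[
\Upsilon|_{t=0}=\Big(\frac\Phi{k-i}\Big)^{\sigma_3/2}e^{-i\pi\sigma_2/4}\,\Psi_0=e^{i\varphi\sigma_3/2}e^{-i\pi\sigma_2/4}.
\]
Then $\Upsilon$ is unitary on both boundary circles, and $\lambda\Upsilon\sigma_3\Upsilon^{-1}=N$. The matrix $\Upsilon\Psi_0^{-1}$ evolves with the coefficient $M+2ikN$, so it stays holomorphic in the strip. Moreover,
\[
M(z+2\pi)=e^{-ia\sigma_3}M(z)e^{ia\sigma_3}-i\dot a\sigma_3,\qquad\text{whence}\qquad\Upsilon(z+2\pi)=e^{-ia\sigma_3}\Upsilon(z).
\]

It follows that $u=\Upsilon^{-1}e^{-is(z-i\beta)\sigma_3}$ is a loop. Let $Y$ be built from the invariant germ $\gamma u$, with $s=a(t)/2\pi$. Then $Y\Upsilon\Psi_0^{-1}$ solves the problem that defines $D$, apart from the normalization at infinity. Hence $\Psi=Y\Upsilon$ up to a constant rotation.

\paragraph{The kurtosis.}
For real $k$, write $\Upsilon=e^{i\varphi\sigma_3/2}e^{-i\varsigma\sigma_2/2}e^{i\Xi\sigma_3}$ with $\cos\varsigma=p/\lambda$. The component of $\dot\Upsilon=M\Upsilon$ along $N$ gives $\dot\Xi=-k\lambda\sqrt P/(k^2+\varrho^2)$. By Lemma~\ref{l:j},
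\[
\E\zeta=\frac{z'}\lambda\,\E\A\cdot N+\Xi'+\frac{p\,\varphi'}{2\lambda}
=\Xi'+\frac p{\lambda\sqrt P}\Big(Cj+\frac{C\rho_0}2+\frac A{2(k^2+\varrho^2)}\Big).
\]
We insert this into \eqref{mom} and use $\sqrt P=1+2k^2-(1-m)/(4k^2)+O(k^{-4})$. The result is
\[
\kappa_\tau=m+2(2\varrho^2-1)^2+\frac d{dt}\Big[Cp\Big(j+\frac{\rho_0}2\Big)\Big].
\]
Since $Cp=-\pi\dot a/\ell$, Lemma~\ref{l:j} and \eqref{rexp} turn this into \eqref{law}. The mean value follows because the mean of $\dn^2$ is $E/K$.

\paragraph{The limit $\tau\to\infty$.}
Up to factors $1+O(m)$, we have $m=2/(\pi\tau)$, $K=\pi/2$, $H=\pi/4$ and $e^{-\ell}=m/64$. Let $\omega=2\pi t/K$. Then $a=\frac\pi2-\frac12\sqrt m\cos\omega+O(m^{3/2})$, and
\begin{align*}
m+2\dn^24t&=2+m\cos2\omega+O(m^2),\\
\tfrac14\ln\theta_1(a)&=\text{const}-\tfrac1{64}m\cos2\omega+O(m^2),\\
2F(a)&=\text{const}-\tfrac\pi4\sqrt m\,e^{-3\ell/4}\cos\omega+O(m^2).
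\end{align*}
These expansions may be differentiated in $t$. The terms of order $m$ cancel in \eqref{law}, which leaves
\[
\kappa_\tau=2-4\pi\sqrt m\,(m/64)^{3/4}\cos\omega+O(m^2).
\]
This is \eqref{54}, and Theorem~\ref{t2} is proved.

\section{Single realizations: proof of Theorem \ref{t3}}\label{s:erg}

We first show that the phase of the oscillation can be read off from $G$. For a matrix with columns $\psi_1,\psi_2$, let $\mathfrak l=\ln(\|\psi_1\|/\|\psi_2\|)$.

\begin{lemma}\label{l:bdry}
For an invariant germ along $S$ there is a sequence $\beta_n\uparrow\beta$ with the following property. Almost surely, for every representative of the germ, each Fourier coefficient of $\mathfrak l$ on $\Im z=\beta_n$ tends to $0$.
\end{lemma}

\begin{proof}
Take $s=0$ and write $Y(z)^*Y(z)=Y(\bar z)^{-1}Y(z)=c+\sum_ld_l\sigma_l$, so that $c^2-|d|^2=1$. Apply \eqref{ward} with $\epsilon=[r(\cdot-z_1)-r(\cdot-z_2)]\sigma_l$ to $d_l/c^2$. The mean of the variation vanishes for real $z_1$. By Lemma~\ref{l:ex} it is holomorphic in $z_1$, so it also vanishes at $z_1=z$. There,
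\[
-i\,\delta(Y^*Y)=-Y^*Y\,[Y^{-1}\partial_zY,\sigma_l]+r(\bar z-z)\,\sigma_lY^*Y+O(c),
\]
uniformly up to the inner circle, away from the two tips of $S$. Summing over $l$ gives
\[
4\,\partial_z\E c^{-1}+r(\bar z-z)\,\E(c^{-1}+2c^{-3})=O(1).
\]
Here $r(\bar z-z)\sim1/(2i(\beta-\Im z))$ and $0<c^{-1}\le1$. Integration shows that $\E c^{-1}/(\beta-\Im z)$ is integrable up to the inner circle, away from the tips. So there is a sequence $\beta_n\uparrow\beta$ along which $c\to\infty$ in probability, for almost every $\Re z$.

The direction of $d$ is uniformly distributed. Therefore $\|\psi_1\|\|\psi_2\|\to\infty$ in the same sense, and $|\mathfrak l|\le\operatorname{artanh}(|d_3|/|d|)$ has uniformly bounded moments. A change of representative alters $\mathfrak l$ by $O(1/(\|\psi_1\|\|\psi_2\|))$.

Given two points of the inner circle, choose a loop equal to $I$ at the first and to $i\sigma_1$ at the second. Asymptotically it preserves $\mathfrak l$ near the first point and reverses its sign near the second. By invariance, the mean of the product of these two values of $\mathfrak l$ tends to $0$. Hence the Fourier coefficients tend to $0$ in mean square, and we pass to a subsequence.
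\end{proof}

\begin{lemma}\label{l:uniq}
There is only one invariant law of germs along $S$, and it is ergodic under the diagonal loops.
\end{lemma}

\begin{proof}
Let $(t_1,\gamma_1)$ and $(t_2,\gamma_2)$, with $t_i\in[0,K)$, have the property in Lemma~\ref{l:bdry}. Suppose that they give the same $G$ at $x=0$, up to rotation. The matrices $\Psi_ie^{-it_i\Omega\sigma_3}$ then differ by this rotation and by a right factor $e^{\chi\sigma_3}$, with $\chi$ locally holomorphic.

The function $2\Re\chi$ is the difference of their functions $\mathfrak l$. It is single-valued and vanishes on $\R$. It is bounded near the cut of $\lambda$ and changes sign across it. Its Fourier coefficients tend to $0$ at the inner circle, so it continues across that circle by reflection. The maximum principle for $|\Re\chi|$ shows that $\chi$ is an imaginary constant. Comparing monodromies around $S$ gives $t_1=t_2$, and then $\gamma_1\sim\gamma_2e^{\chi\sigma_3}$. Thus, outside a null set and modulo constant diagonal loops, $(t,\gamma)$ is a measurable function of $G$.

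Now condition on an event of positive probability that is invariant under the diagonal loops. The flows \eqref{flows} still preserve the measure, so by Lemma~\ref{l:rig} the law of $G$ is unchanged. The event is a function of $G$, so it has probability one. Finally, the average of two invariant laws is invariant and hence ergodic, which forces the two laws to coincide.
\end{proof}

We now work in the $L^2$ space of functions of $\gamma$ that are unchanged by constant diagonal loops. Let $\mathsf U(\chi)$ denote the action of $e^{i\chi\sigma_3}$. By \eqref{per}, the translations in Theorem~\ref{t3} act through $\mathsf U(x\lambda)$ and $\mathsf U(K\Omega)$. Let $\Pi_0$ be the projection onto their common fixed vectors, and let $g=\Pi_0g$.

Let $v$ be a vector field that is holomorphic near $S$, tangent to $S$, and zero at its ends. Let $\varphi_\delta$ be its flow. By Lemma~\ref{l:uniq}, the maps $\gamma\mapsto\gamma\circ\varphi_\delta$ preserve the law, so they act as a strongly continuous unitary group. Hence the projections $\Pi_\delta$ associated with $\lambda\circ\varphi_\delta$ and $K\Omega\circ\varphi_\delta$ tend strongly to $\Pi_0$ as $\delta\to0$.

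All the operators $\mathsf U(\chi)$ commute. So $\Pi_\delta g$ is fixed by $\mathsf U(n(\chi\circ\varphi_\delta-\chi))$ for $n\in\mathbb Z$ and $\chi\in\{\lambda,K\Omega\}$. Let $\delta\to0$ with $n\delta$ tending to an arbitrary real number. We conclude that $g$ is fixed by $\mathsf U(v\lambda')$ and $\mathsf U(v\Omega')$ for every such $v$.

On $S$, neither $\lambda'$ nor $\lambda\sqrt P\,\Omega'=-(2P+\tau\,dm/d\tau)$ vanishes. The functions $v\lambda'$, $v\Omega'$, $\lambda$ and $1$ therefore span all real-analytic real functions on the inner circle. Since $e^{iK\Omega}$ has winding number $\pm1$, the function $g$ is fixed by all diagonal loops. By Lemma~\ref{l:uniq} it is constant.

This proves the ergodicity. The second assertion of Theorem~\ref{t3} follows from Theorem~\ref{t1} and the mean ergodic theorem.

\section{Discussion and open problems}\label{s:disc}

For localized perturbations, the asymptotic stage of modulational instability is universal \cite{bm}. Theorems~\ref{t1}--\ref{t3} give a counterpart for noise that holds on the whole logarithmic time scale beyond onset. The spectrum of the noise is forgotten, and its amplitude enters only through $\tau=t/L$.

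The exponent $5/4$ is the sum of two contributions. The parameter $a(t)$ oscillates with an amplitude of order $\tau^{-1/2}$. The random field responds to it through the second eigenmode of the heat equation \eqref{heat}, whose relative size is $e^{-3\ell/4}\asymp\tau^{-3/4}$. The simulations in \cite{az} use a fixed noise level and a finite time window, whereas we let $\eps\to0$ before $\tau\to\infty$. A numerical test of the full formula \eqref{law}, which has no adjustable parameter apart from the phase, would be of interest.

Several questions are not answered here. We expect the theorems to hold for additive initial noise, which also contains decaying and neutral modes, and for a single fixed spectrum. We also expect the phase of the oscillation to be asymptotically the same for all realizations, so that \eqref{law} also governs the plain ensemble average at a fixed time. Proving this would require control of the phase with an error $o(1)$, which is well beyond the leading-order estimate in Lemma~\ref{l:lln}.

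\section*{Appendix: existence of invariant germs}

We use the following consequence of Pickrell's theorem (\cite{pick}; see also \cite[Theorem 0.1]{pick2}), obtained by projecting his measure to the formal Grassmannian.

\smallskip
\emph{There is a random formal series $g=I+g_1\omega^{-1}+g_2\omega^{-2}+\dots$ with determinant $1$ whose class in $SL_2(\C[\omega])\backslash SL_2(\C((\omega^{-1})))$ has a law invariant under right multiplication by $SU(2)$-valued trigonometric polynomials on $|\omega|=1$.}

\smallskip
The classes that have a representative of this form make up the big cell. We show that $g$ almost surely converges for $|\omega|>1$.

Write $g^{-1}\partial_\omega g=\sum_{n\ge1}A_n\omega^{-n-1}$. For a polynomial $p$ of degree less than $n$, let $(y_1,y_2)=[(0,p)g^{-1}]_+\,g$ and $T_np=[\omega^ny_1]_+$. The class of $g(I+c\,\omega^nE_{12})$ lies outside the big cell exactly when $\det(1+cT_n)=0$. Up to sign, the map $p\mapsto y_1$ has the kernel $(g(\omega')^{-1}g(\omega))_{21}/(\omega-\omega')$. Hence $|\tr T_n|=|(A_n)_{21}|$.

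Consider the copy of $SL_2(\C)$ generated by $\omega^nE_{12}$ and $\omega^{-n}E_{12}^T$. Its lower triangular elements preserve the big cell. So the elements that move $g$ out of the big cell form a set of at most $n+1$ points of $\mathbb P^1$, on which $c$ is an affine coordinate. The law of this set is rotation invariant. It therefore meets the disk $|c|\le n^{-2}$ with probability at most $(n+1)n^{-4}$.

By the Borel-Cantelli lemma, $|(A_n)_{21}|\le n^3$ for all large $n$. Invariance under constant loops gives polynomial bounds for the other entries. Thus $g^{-1}\partial_\omega g$, and with it $g$, is holomorphic for $|\omega|>1$.

If $S$ is an analytic Jordan domain with Riemann map $\omega(k)$, put $\gamma=g(\omega(k))$. By Trotter's product formula, as in \cite[Section 3.5]{ps}, every loop is a limit of $SU(2)$-valued trigonometric polynomials, uniformly in some neighborhood of the circle. By continuity of $\mathcal R$, the germ $\gamma$ is invariant.

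\end{document}
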